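\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{{\mathbb{E}}}
\renewcommand{\S}{{\mathbb{S}}}
\newcommand{\F}{{\mathcal{F}}}
\newcommand{\A}{{\mathcal{A}}}
\newcommand{\J}{{\mathcal{J}}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Piercing $k$-wise intersecting balls]{A dimension-free Gallai-type theorem and piercing of $k$-wise intersecting balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if every $n$ members of a finite family of balls in $\E^n$ have a common point, then seven points pierce the family. The radii are arbitrary. The best previous bounds, due to Karasev, grow linearly with $n$, even for congruent balls. More generally, if every $k$ members have a common point, then the number of points needed is bounded in terms of $n-k$ alone. We also prove that in the worst case this number lies between $e^{cn/k}$ and $C(n-k+2)^4e^{n/k}$. In particular, it is polynomial in $n$ exactly when $k$ is at least of order $n/\log n$.
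\end{abstract}

\maketitle

\section{Introduction and main results}

A family $\F$ of sets is \emph{pierced} by a set of points if each member of $\F$ contains one of these points. We call $\F$ \emph{$k$-wise intersecting} if any $k$ or fewer of its members have a common point. By Helly's theorem, one point pierces a finite $(n+1)$-wise intersecting family of convex sets in $\E^n$. For $n$-wise intersecting convex sets no bound is possible, as hyperplanes in general position show. Bounds below the Helly number therefore depend on the shape of the sets. They are the subject of Gallai-type problems, surveyed in~\cite{Ec}. Here we treat closed Euclidean balls of arbitrary positive radii.

For $2\le k\le n$, let $G(n,k)$ be the least number of points that suffices to pierce each finite $k$-wise intersecting family of balls in $\E^n$. Gallai's original problem was to find $G(2,2)$, and the answer $G(2,2)=4$ is due to Danzer~\cite{Da}, see also Stach\'o~\cite{St}. The planar problem extends to higher dimensions in two natural ways, namely $k=2$ and $k=n$. In the first case the growth is exponential: Arman, Bondarenko, Prymak and Radchenko~\cite{ABPR} showed that
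\begin{equation}\label{eq:pairwise}
(2/\sqrt3-o(1))^n\le G(n,2)\le(\sqrt{3/2}+o(1))^n.
\end{equation}

The second case, in which Helly's hypothesis is missed by one, was studied by Karasev~\cite{Ka}. He proved that $G(n,n)\le 3(n+1)$ for $n\ge5$ and $G(n,n)\le4(n+1)$ for $n\le4$, and that $n+1$ points suffice for congruent balls. To our knowledge, these bounds have not been improved, and it was not known whether $G(n,n)$ tends to infinity. Our main result is that it does not.

\begin{theorem}\label{thm:seven}
$G(n,n)\le7$ for all $n\ge2$. That is, every finite $n$-wise intersecting family of closed balls in $\E^n$ can be pierced by seven points.
\end{theorem}

This is a special case of a bound which depends on $n$ and $k$ only through their difference. For $p\ge2$ and $0<\theta<\pi/2$, let $N(p,\theta)$ be the least size of a \emph{$\theta$-net} in the unit sphere $\S^{p-1}\subset\E^p$, that is, of a set of unit vectors such that every unit vector is within angle $\theta$ of one of them.

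\begin{theorem}\label{thm:codim}
$G(n,k)\le 1+N(n-k+2,\pi/6)$ for all $2\le k\le n$.
\end{theorem}

Theorem~\ref{thm:seven} follows because $N(2,\pi/6)=6$. For $k=2$, Theorem~\ref{thm:codim} is Danzer's bound (see~\cite[(4.4)]{Ec}), which comes from looking at a smallest ball of the family. We look instead at $k-1$ balls whose intersection is smallest in a suitable sense, and cut the family by a flat of dimension $n-k+2$ orthogonal to the affine hull of their centers. An exchange argument, similar to a pivot step of the simplex method, shows that within this flat the chosen intersection plays the role of a smallest ball.

We next consider the whole range of $k$. The covering estimates of Rogers~\cite{Ro} and of B\"or\"oczky and Wintsche~\cite{BW} give an absolute constant $C_0$ such that
\begin{equation}\label{eq:cover}
N(p,\theta)\le C_0\,p^2(\sin\theta)^{1-p},\qquad p\ge2,\quad 0<\theta<\pi/2.
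\end{equation}
The bound of Theorem~\ref{thm:codim} is exponential in $n-k$. When $k$ is large, this dependence can be made polynomial.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that for all $2\le k\le n$,
\[
G(n,k)\le C(n-k+2)^4\Bigl(\frac{k}{k-1}\Bigr)^{n/2}\le C(n-k+2)^4e^{n/k}.
\]
\end{theorem}

For $k=2$ this is weaker than~\eqref{eq:pairwise}, but the order $n/k$ of the exponent is correct for every $k$.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that $G(n,k)\ge e^{cn/k}$ for all $2\le k\le n$.
\end{theorem}

The last two theorems have the following immediate consequence.

\begin{corollary}
Uniformly for $2\le k\le n/\log n$, we have $\log G(n,k)=\Theta(n/k)$. If $k=k(n)$, then $G(n,k)=e^{o(n)}$ if and only if $k\to\infty$, and $G(n,k)=n^{O(1)}$ if and only if $k=\Omega(n/\log n)$.
\end{corollary}

Two questions remain open. We do not determine the exact value of $G(n,n)$ for $n\ge3$, which lies between $2$ and $7$. Also, $G(n,k)$ is bounded when $n-k$ is bounded and unbounded when $k=o(n)$, but we do not know whether it is bounded for, say, $k=\lceil n/2\rceil$.

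Section~\ref{sec:codim} contains the proof of Theorem~\ref{thm:codim}, and hence of Theorem~\ref{thm:seven}. Theorems~\ref{thm:upper} and~\ref{thm:lower} are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}.

\section{Dimension-free upper bound on $G(n,k)$}\label{sec:codim}

For a ball $B$ with center $c_B$ and radius $r_B$, let
\[
P_B(x):=\|x-c_B\|^2-r_B^2
\]
be the power of $x$ with respect to $B$. Thus $x\in B$ if and only if $P_B(x)\le0$. A \emph{weight} on a finite family of balls is a collection $\lambda=(\lambda_B)$ of nonnegative numbers with sum $1$, and $\delta_B$ is the weight concentrated on $B$. Put $c(\lambda):=\sum\lambda_Bc_B$. Completing the square, we find a number $\rho(\lambda)$, depending continuously on $\lambda$, such that
\begin{equation}\label{eq:rho}
\rho(\lambda)=\|x-c(\lambda)\|^2-\sum_B\lambda_BP_B(x)\qquad\text{for all }x\in\E^n.
\end{equation}
We need the following standard instance of convex duality.

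\begin{lemma}\label{lem:dual}
Let $\A$ be a finite nonempty family of balls and $L\subset\E^n$ an affine subspace. The balls of $\A$ have a common point in $L$ if and only if $\rho(\lambda)\ge\dist(c(\lambda),L)^2$ for every weight $\lambda$ on $\A$. In particular, they have a common point if and only if $\rho(\lambda)\ge0$ for every such $\lambda$.
\end{lemma}

\begin{proof}
Necessity follows by substituting a common point into~\eqref{eq:rho}. Conversely, let $x_0$ minimize $\max_{B\in\A}P_B$ on $L$, and let $M$ be the minimum. Some convex combination of the gradients along $L$ of those $P_B$ with $P_B(x_0)=M$ vanishes at $x_0$. If $\lambda$ is the corresponding weight, then $x_0$ minimizes $\sum\lambda_BP_B$ on $L$. By~\eqref{eq:rho}, $M=\dist(c(\lambda),L)^2-\rho(\lambda)\le0$.
\end{proof}

In this section and the next, $\F$ is a finite $k$-wise intersecting family of balls in $\E^n$, where $2\le k\le n$. We may assume that $|\F|>k$, since otherwise one point pierces $\F$. For $1\le j\le k$, define
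\[
s_j:=\min\{\rho(\lambda):\lambda\text{ is a weight on $\F$ supported on at most $j$ balls}\}.
\]
For example, $s_1$ is the square of the smallest radius. By Lemma~\ref{lem:dual},
\[
s_1\ge s_2\ge\dots\ge s_k\ge0.
\]
The next lemma is the main step of the paper.

\begin{lemma}\label{lem:pivot}
Let $1\le j\le k-1$. There are a point $z$ and a linear subspace $V\subset\E^n$ of dimension $n-j+1$ such that every $B\in\F$ satisfies
\begin{equation}\label{eq:pivot}
P_B(z)+s_j\le\min\Bigl\{q_B^2,\ 2q_B\sqrt{s_j-s_{j+1}}\Bigr\},
\end{equation}
where $q_B$ is the length of the orthogonal projection of $c_B-z$ onto $V$.
\end{lemma}

\begin{proof}
Among the weights attaining the minimum in the definition of $s_j$, choose a weight $\lambda$ whose support $\J$ is as small as possible. Put $z:=c(\lambda)$ and $a_B:=P_B(z)+s_j$ for $B\in\F$. By~\eqref{eq:rho} with $x=z$, every weight $\kappa$ on $\F$ satisfies
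\begin{equation}\label{eq:kappa}
\rho(\kappa)=s_j+\|c(\kappa)-z\|^2-\sum_B\kappa_Ba_B.
\end{equation}
Taking $\kappa=\lambda$ gives $\sum\lambda_Ba_B=0$. Hence, for $B\in\F$ and $0\le t\le1$,
\[
\rho\bigl((1-t)\lambda+t\delta_B\bigr)=s_j+t^2\|c_B-z\|^2-ta_B.
\]
If $|\J\cup\{B\}|\le j$, then the left-hand side is at least $s_j$, and letting $t\to0$ shows that $a_B\le0$. When $|\J|<j$, this applies to all $B\in\F$, so~\eqref{eq:pivot} holds for any $V$.

Now suppose that $|\J|=j$. We have $a_A\le0$ for $A\in\J$ and $\sum\lambda_Aa_A=0$, so $a_A=0$ for all $A\in\J$. The centers of the balls of $\J$ are affinely independent. Indeed, otherwise $z=c(\kappa)$ for a weight $\kappa$ supported on a proper subfamily of $\J$, and $\rho(\kappa)=s_j$ by~\eqref{eq:kappa}, contrary to the choice of $\lambda$. So these centers span an affine subspace $H\ni z$ of dimension $j-1$. We set $V:=(H-z)^\perp$.

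Fix $B\in\F$ with $a_B>0$, as there is nothing to prove for the other balls. Then $B\notin\J$. Write
\[
c_B=v+\sum_{A\in\J}\mu_Ac_A,\qquad\text{where } v\in V,\quad \sum_{A\in\J}\mu_A=1.
\]
Here $\|v\|=q_B$, and the coefficients $\mu_A$ may have either sign. Extend $\mu$ by zero outside $\J$, and let
\[
\kappa(t):=\lambda+t(\delta_B-\mu),\qquad t_0:=\min\{\lambda_A/\mu_A:A\in\J,\ \mu_A>0\}>0.
\]
For $0\le t\le t_0$, the vector $\kappa(t)$ is a weight supported on $\J\cup\{B\}$. Its entry at $B$ is $t$, so $t_0\le1$. Since $c(\kappa(t))=z+tv$, formula~\eqref{eq:kappa} gives
\[
\rho(\kappa(t))=s_j+t^2q_B^2-ta_B.
\]
At $t=t_0$ some ball of $\J$ leaves the support, so $\rho(\kappa(t_0))\ge s_j$. Therefore
\[
a_B\le t_0q_B^2\le q_B^2,
\]
which is the first bound in~\eqref{eq:pivot}. It also follows that $q_B>0$ and that $t_1:=a_B/(2q_B^2)$ lies in $[0,t_0]$. Thus $\kappa(t_1)$ is a weight supported on at most $j+1$ balls, and
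\[
s_{j+1}\le\rho(\kappa(t_1))=s_j-\frac{a_B^2}{4q_B^2}.
\]
This is the second bound.
\end{proof}

The lemma will be combined with the following observation. Let $U$ be a $\theta$-net in the unit sphere of $V$. For each $B\in\F$ there is $u\in U$ with $u\cdot(c_B-z)\ge q_B\cos\theta$, and then
\begin{equation}\label{eq:net}
P_B(z+tu)\le P_B(z)+t^2-2tq_B\cos\theta\qquad\text{for all }t\ge0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
Apply Lemma~\ref{lem:pivot} with $j=k-1$, so that $\dim V=n-k+2$. If $s_{k-1}=0$, then $s_k=0$, and~\eqref{eq:pivot} shows that $z$ pierces $\F$. Otherwise, rescale so that $s_{k-1}=1$. As $s_k\ge0$, every $B\in\F$ satisfies
\begin{equation}\label{eq:scaled}
P_B(z)\le\min\{q_B^2-1,\ 2q_B-1\}.
\end{equation}

The rest is Danzer's argument, carried out in the flat $z+V$. Let $U$ be a $\pi/6$-net of size $N(n-k+2,\pi/6)$ in the unit sphere of $V$. We claim that $\{z\}\cup(z+\sqrt3\,U)$ pierces $\F$. If $q_B\le1$, then $z\in B$ by~\eqref{eq:scaled}. If $q_B>1$, then by~\eqref{eq:net} and~\eqref{eq:scaled} there is $u\in U$ such that
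\[
P_B(z+\sqrt3\,u)\le P_B(z)+3-3q_B\le\min\{(q_B-1)(q_B-2),\ 2-q_B\}.
\]
The first expression in the minimum is nonpositive for $1<q_B\le2$, and the second for $q_B\ge2$. Hence $z+\sqrt3\,u\in B$.
\end{proof}

\section{Upper bounds on $G(n,k)$ for large $n-k$}\label{sec:upper}

We prove two bounds, each of which reduces piercing to covering a sphere by caps that are close to hemispheres when $k$ is large.

The first uses a sphere of dimension $n$. We choose a stereographic projection adapted to the family, a device familiar from the separator theorem of Miller, Teng, Thurston and Vavasis~\cite{MTTV}. We then apply Maurey's averaging argument, as in the dimension-free Helly theorem of Adiprasito, B\'ar\'any, Mustafa and Terpai~\cite{ABMT}.

\begin{lemma}\label{lem:stereo}
$G(n,k)\le N\bigl(n+1,\arccos(1/\sqrt k)\bigr)$.
\end{lemma}

\begin{proof}
We may assume that $\F$ has no common point. Then $\max_BP_B(x)$ is bounded below by a positive constant and tends to infinity with $\|x\|$. Consider
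\[
f(x,h):=\max_{B\in\F}\frac{P_B(x)+h^2}{2hr_B},\qquad x\in\E^n,\quad h>0.
\]
If $R$ is the largest radius, then $f(x,h)\ge(\max_BP_B(x)+h^2)/(2hR)$. So $f$ has compact sublevel sets and attains a minimum $\eta>0$. After a translation and a dilation, we may assume that the minimum is attained at $(0,1)$. For $B\in\F$, put
\[
\eta_B:=\frac{P_B(0)+1}{2r_B}\le\eta,\qquad v_B:=(c_B,\ \eta_Br_B-1)\in\E^{n+1}.
\]
The inverse stereographic projection $\sigma(x):=(2x,\|x\|^2-1)/(\|x\|^2+1)$ maps $\E^n$ onto $\S^n$ with the north pole removed. Direct computation gives
\[
\|v_B\|^2=r_B^2(1+\eta_B^2),\qquad \sigma(x)\cdot v_B-\eta_Br_B=-\frac{P_B(x)}{\|x\|^2+1}.
\]
With $w_B:=v_B/\|v_B\|$ and the increasing function $\psi(t):=t/\sqrt{1+t^2}$, we obtain
\begin{equation}\label{eq:cap}
x\in B\quad\Longleftrightarrow\quad\sigma(x)\cdot w_B\ge\psi(\eta_B).
\end{equation}

The convex function $\max_B(P_B(x)+h^2-2\eta r_Bh)$ is nonnegative for $h>0$ and vanishes at $(0,1)$. The terms attaining the maximum there are those with $\eta_B=\eta$, and their gradients are $-2v_B$. Hence the origin is a convex combination of these $v_B$, and so also of the corresponding $w_B$. Draw $B_1,\dots,B_k$ independently, with probabilities given by the coefficients of the latter combination. The vector $w:=\frac1k\sum_iw_{B_i}$ has expected squared norm $1/k$, so $\|w\|\le1/\sqrt k$ for some outcome. If $x$ is a common point of these $B_1,\dots,B_k$, then~\eqref{eq:cap} yields
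\[
\psi(\eta)\le\sigma(x)\cdot w\le1/\sqrt k.
\]

Thus $\psi(\eta_B)\le1/\sqrt k$ for all $B\in\F$. Take a smallest $\arccos(1/\sqrt k)$-net in $\S^n$ and rotate it so that it misses the north pole. By~\eqref{eq:cap}, its preimage under $\sigma$ pierces $\F$.
\end{proof}

The second bound lowers the dimension of the sphere. If two consecutive numbers $s_j$ are close, then Lemma~\ref{lem:pivot} applies directly. Otherwise the $s_j$ decay geometrically, and we split the family in two. The balls with large $q_B$ are pierced by a net, as the large balls are in~\cite{ABPR}, and the remaining balls turn out to have a common point.

\begin{lemma}\label{lem:scales}
Let $l$ be an integer with $4\le l\le k-1$, and define $\theta\in(0,\pi/2)$ by $(\sin\theta)^{l-1}=1/l$. Then
\[
G(n,k)\le1+N(n-k+l+1,\theta).
\]
\end{lemma}

\begin{proof}
Put $p:=n-k+l+1\le n$ and $\gamma:=\cos^2\theta$. Since $l\ge4$,
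\[
(1-2/l)^{l-1}\ge(1-2/l)^l\ge1/16\ge l^{-2}=(1-\gamma)^{l-1},
\]
so $\gamma\ge2/l$. We will apply Lemma~\ref{lem:pivot} with some $j\ge k-l$, which gives $\dim V\le p$. Enlarging $V$ does not decrease any $q_B$, so we may assume that~\eqref{eq:pivot} holds with $\dim V=p$. In both cases below, $U$ is a $\theta$-net of size $N(p,\theta)$ in the unit sphere of $V$.

Suppose first that $s_j-s_{j+1}\le\gamma s_j$ for some $j$ with $k-l\le j\le k-2$. Apply Lemma~\ref{lem:pivot} with this $j$. By~\eqref{eq:net} and~\eqref{eq:pivot}, for each $B\in\F$ there is $u\in U$ with
\[
P_B(z+\sqrt{s_j}\,u)\le P_B(z)+s_j-2q_B\sqrt{\gamma s_j}\le0.
\]
So $z+\sqrt{s_j}\,U$ pierces $\F$.

Otherwise, $s_{j+1}<(1-\gamma)s_j$ for each of these $l-1$ indices. With $S:=s_{k-l}$, we get $s_{k-1}\le S/l^2\le\gamma^2S/4$. Lemma~\ref{lem:pivot} with $j=k-1$ now gives
\[
P_B(z)\le2q_B\sqrt{s_{k-1}}\le\gamma q_B\sqrt S\qquad\text{for all }B\in\F.
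\]
If $q_B\ge\sqrt S$, then by~\eqref{eq:net} there is $u\in U$ with
\[
P_B(z+\sqrt{\gamma S}\,u)\le\gamma q_B\sqrt S+\gamma S-2\gamma q_B\sqrt S\le0.
\]
So $z+\sqrt{\gamma S}\,U$ pierces all such balls.

The centers of the remaining balls lie within distance $\sqrt S$ of the flat $L:=z+V^\perp$, which has dimension $k-l-1$. If $\lambda$ is a weight supported on at most $k-l$ of these balls, then convexity of the distance and the definition of $S$ give
\[
\dist(c(\lambda),L)^2\le S\le\rho(\lambda).
\]
By Lemma~\ref{lem:dual}, any $k-l$ or fewer of the remaining balls have a common point in $L$. By Helly's theorem in $L$, one further point pierces all of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $m:=n-k+2\ge2$. If $k\ge m+3$, apply Lemma~\ref{lem:scales} with $l=m+2$. Then $n-k+l+1=2m+1$ and $(\sin\theta)^{-2m}=l^{2m/(m+1)}\le l^2$, so~\eqref{eq:cover} gives
\[
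G(n,k)\le1+C_0(2m+1)^2(m+2)^2.
\]
If $k\le m+2$, then $n\le2m$, and Lemma~\ref{lem:stereo} together with~\eqref{eq:cover} gives
\[
G(n,k)\le C_0(2m+1)^2\Bigl(\frac k{k-1}\Bigr)^{n/2}.
\]
This proves the first inequality of the theorem. The second follows from $\log\frac k{k-1}\le\frac1{k-1}\le\frac2k$.
\end{proof}

\section{Lower bound on $G(n,k)$}\label{sec:lower}

We use the restricted isometry property of random matrices in the following form, see~\cite[Th.~9.2]{FR}. There is an absolute constant $C_1$ such that, whenever integers $1\le s\le M$ satisfy $n\ge C_1s\log(eM/s)$, one can find $x_1,\dots,x_M\in\E^n$ with
\begin{equation}\label{eq:rip}
\frac12\sum_i\lambda_i^2\le\Bigl\|\sum_i\lambda_ix_i\Bigr\|^2\le\frac32\sum_i\lambda_i^2
\end{equation}
for every real vector $\lambda$ having at most $s$ nonzero entries.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Given points $x_i$ and a number $0<b<\min_i\|x_i\|^2$, consider the balls with centers $x_i$ and radii $(\|x_i\|^2-b)^{1/2}$. The origin has power $b$ with respect to each of them, so~\eqref{eq:rho} becomes
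\begin{equation}\label{eq:orth}
\rho(\lambda)=\Bigl\|\sum_i\lambda_ix_i\Bigr\|^2-b.
\end{equation}

First let the $x_i$ be the vertices of a regular simplex inscribed in $\S^{n-1}$, and let $b=1/n^2$. The facets of the simplex are at distance $1/n$ from its center, the origin. By Lemma~\ref{lem:dual}, any $n$ of the balls have a common point, but all $n+1$ do not. Hence $G(n,k)\ge2$.

Now put $a:=n/(4C_1k)$ and $T:=\lfloor e^{a-1}\rfloor$. If $a\le2$, then $G(n,k)\ge2>e^{a/3}$. If $a>2$, choose points satisfying~\eqref{eq:rip} with $s=4k$ and $M=4kT$, which is possible since $C_1s\log(eT)\le n$. Take $b=1/(2k)$, and note that $b<1/2\le\|x_i\|^2$ for all $i$.

A weight supported on at most $k$ balls has $\sum\lambda_i^2\ge1/k$, so $\rho(\lambda)\ge0$ by~\eqref{eq:rip} and~\eqref{eq:orth}. Thus the family is $k$-wise intersecting. On the other hand, the uniform weight on any $4k$ balls has
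\[
\rho(\lambda)\le\frac3{8k}-\frac1{2k}<0,
\]
so each point lies in fewer than $4k$ of the $4kT$ balls. Consequently, $G(n,k)\ge T+1>e^{a-1}>e^{a/3}$. The theorem follows with $c=1/(12C_1)$.
\end{proof}

\end{document}
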